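# The diameter of lattice polytopes in an arbitrary convex set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotics of the largest graph diameter of a lattice polytope contained in a large convex body $K\subset\mathbb R^d$. The answer is an explicit constant times the largest diameter, in the Blaschke metric, of a smooth convex body inside $K$. No smoothness is asked of $K$. In particular, the largest diameter of a lattice polytope in $[0,k]^d$ is asymptotic to a constant multiple of $k^{d/(d+1)}$. For every $d\ge3$ this constant exceeds the one for zonotopes, which disproves a conjecture of Deza, Manoussakis and Onn.

## 1. Introduction

Fix $d\ge2$. For a convex body $K\subset\mathbb R^d$, let $\delta(K)$ be the largest diameter of the graph of a polytope $P\subset K$ with vertices in $\mathbb Z^d$. We compare $\delta(K)$ with a continuous quantity. Call a convex body $L$ *regular* if its boundary is smooth with positive Gauss curvature $\mathcal K$. Let $\ell(L)$ be the diameter of $\partial L$ in the Blaschke metric $\mathcal K^{-1/(d+1)}\mathrm{II}$, where $\mathrm{II}$ is the second fundamental form, and put
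$$\mathcal D(K)=\sup\{\ell(L): L\subset K\text{ regular}\}.$$
Write $\operatorname{lw}(K)$ for the lattice width of $K$, and $\kappa_j$ for the volume of the $j$-dimensional unit ball. Our main result is the following.

**Theorem 1.1.** *As $\operatorname{Vol}(K)\to\infty$ among convex bodies with*
$$\operatorname{lw}(K)\ge \operatorname{Vol}(K)^{1/(d+1)}\log^{d+1}\operatorname{Vol}(K),\tag{1.1}$$
*we have*
$$\frac{\delta(K)}{\mathcal D(K)}\to c_d:=\left(\frac{\kappa_{d-1}(d+1)^d}{\zeta(d)\,(d+2)^{(d+2)/2}}\right)^{1/(d+1)}.\tag{1.2}$$

Condition (1.1) holds for all large dilates of any fixed body. For such dilates in the plane, (1.2) is the theorem of Bárány and Prodromou [4] on lattice polygons with many vertices. A polygon has only two routes between a pair of vertices. In higher dimensions we must find a short route for the upper bound, and block every route for the lower bound.

The proof also gives the size of $\mathcal D(K)$.

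**Theorem 1.2.** *For every convex body, $\mathcal D(K)\asymp\operatorname{Vol}(K)^{1/(d+1)}$, with constants depending only on $d$.*

For $d\ge3$, the exponent $1/(d+1)$ in (1.1) cannot be lowered. By the case of dimension $d-1$, a facet of $[0,a]^{d-1}\times[0,b]$ contains lattice polytopes of diameter $\gg a^{(d-1)/d}$. This outgrows $\operatorname{Vol}^{1/(d+1)}$ when $b=o(\operatorname{Vol}^{1/(d+1)})$.

Our way of obtaining uniformity in $K$ comes from Pardon's work on random polygons [18]. He decomposes a polygon according to the directions of its edges and measures directions in an affine invariant way. Compactness modulo the affine group then takes the place of boundary regularity. Here an affine invariant *metric* on directions resembles his measure.

Three other ingredients have earlier sources. Counting the walls met by a path in the normal fan is standard in the study of the shadow simplex method [5, 7]. The separation of short edges from long ones goes back to Jarník [14]. Zonoids appear as limits of sums of primitive vectors in [3].

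### 1.1. Lattice polytopes in a cube

The most studied case is $\delta(d,k):=\delta([0,k]^d)$. Naddef [16] showed that $\delta(d,1)=d$, and Kleinschmidt and Onn [15] that $\delta(d,k)\le kd$. Del Pia and Michini [8] and Deza and Pournin [10] improved this, the latter to $kd-\lceil2d/3\rceil-(k-3)$ for $k\ge3$. In the plane, $\delta(2,k)\sim6(k/2\pi)^{2/3}$ [1, 2]. For fixed $d\ge3$, the upper bounds known to us are all linear in $k$.

The known lower bounds come from zonotopes. Let $\delta_z(d,k)$ be the largest diameter of a lattice zonotope in $[0,k]^d$. It has order $k^{d/(d+1)}$ for fixed $d$ [12], and it was determined exactly in [11]. Deza, Manoussakis and Onn [9] conjectured that $\delta(d,k)=\delta_z(d,k)$ for all $d$ and $k$. We show that zonotopes give the right exponent and the wrong constant.

**Corollary 1.3.** *For every $d\ge2$,*
$$\lim_{k\to\infty}\frac{\delta(d,k)}{k^{d/(d+1)}}=c_d\,\mathcal D([0,1]^d)\in(0,\infty).$$

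**Corollary 1.4.** *For every $d\ge3$, we have $\liminf_{k\to\infty}\delta(d,k)/\delta_z(d,k)>1$.*

The inequality $\delta(d,k)\le\lfloor(k+1)d/2\rfloor$, also conjectured in [9], does hold for $k$ large in terms of $d$, by Corollary 1.3. We do not evaluate $\mathcal D([0,1]^d)$ for $d\ge3$. The analogous extremal problem for affine surface area is studied in [13].

## 2. The basic decomposition

We will move $K$ by affine maps, so we work with a general lattice $\Gamma$. Put
$$\theta=(\det\Gamma)^{1/(d+1)},\qquad \Lambda=\theta^{-1}\Gamma,$$
so that $\det\Lambda=\theta$. Let $\Lambda'$ be the set of primitive vectors of $\Lambda$. For $v\ne0$, let $\sigma_v$ be $|v|^{-1}$ times Lebesgue measure on $v^\perp$.

Let $P$ be a $d$-dimensional polytope with vertices in $\Gamma$ and support function $h$. For almost every $\nu\in\mathbb R^d$, the point $x(\nu)=\nabla h(\nu)$ is a vertex. Each edge $E$ is a translate of $[0,m_E\theta v_E]$, with $v_E\in\Lambda'$ and $m_E\ge1$. Its normal cone, which we call a *wall*, lies in $v_E^\perp$. Let $\sigma_E$ be the restriction of $\sigma_{v_E}$ to this wall.

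Fix a vertex $x_0$ and set $F(\nu)=\theta\operatorname{dist}(x_0,x(\nu))$, where $\operatorname{dist}$ is graph distance. Both $\nabla h$ and $F$ are piecewise constant. Adding up their jumps, we get the following identities of measures:
$$D^2h=\theta\sum_E m_E\,v_Ev_E^T\,\sigma_E,\tag{2.1}$$
$$\nabla F=\theta\sum_E\varepsilon_E\,v_E\,\sigma_E,\qquad|\varepsilon_E|\le1.\tag{2.2}$$
Walls of distinct parallel edges have disjoint relative interiors, so
$$\sum_{E\parallel v}\sigma_E\le\sigma_v.\tag{2.3}$$

Thus curvature is a second moment of the edge vectors, the growth of distance is a first moment, and the density of edge vectors is bounded. The proof consists in optimizing under these constraints.

- Section 4 solves the local problem. After an affine normalization, its solution is a single ellipsoid.
- Section 5 bounds the cost of leaving an arbitrary vertex (Proposition 5.1).
- Section 6 obtains the upper bound by compactness (Proposition 6.1).
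- Section 7 glues local zonotopes to attain that bound (Proposition 7.1).

Sections 8–10 deduce the results of the Introduction.

## 3. Notation and definitions

Constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $d$ unless indicated. We write $B$ for the unit ball, $B(u,t)=u+tB$, $S=\partial B$ and $\zeta=\zeta(d)$. The mean of $f$ over a set $U$ is $\operatorname{avg}_Uf$. Quadratic forms are identified with symmetric matrices. The quantity $\delta(K,\Gamma)$ is defined like $\delta(K)$, with $\Gamma$ in place of $\mathbb Z^d$.

Let $\mu$ be the covering radius of $\Lambda$ and $\lambda_1\le\dots\le\lambda_d$ its successive minima. We use the following standard facts from the geometry of numbers [6]:
$$\lambda_d\le2\mu,\qquad\lambda_1\cdots\lambda_d\asymp\det\Lambda,\qquad\#(\Lambda\cap rB)\ll\prod_i(1+r/\lambda_i).\tag{3.1}$$
We also use the transference theorem: the covering radius of a lattice, times the length of a shortest nonzero dual vector, is $\ll1$.

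**Definition 3.1.** A sequence of lattices $\Gamma_n$ is *fine* if $\theta\to0$ and $\mu\log^d(1/\theta)\to0$.

Here and below we omit the index $n$ on $\theta$, $\mu$ and $\Lambda$. For example, $\Gamma_n=n^{-1}\mathbb Z^d$ is fine.

**Lemma 3.2.** *Along a fine sequence,*
$$\theta\,\#(\Lambda'\cap C)\to\zeta^{-1}\operatorname{Vol}(C)$$
*uniformly over convex subsets $C$ of a fixed ball. Consequently $\theta\sum_{v\in\Lambda'}\phi(v)\to\zeta^{-1}\int\phi$ for every bounded, compactly supported, almost everywhere continuous $\phi$.*

The proof is in the Appendix.

In Sections 5–7 we fix a fine sequence $\Gamma_n$ and convex bodies $K_n\to K$ in the Hausdorff metric, where $B\subset K\subset dB$. The index $n$ is always taken large.

For upper bounds it is enough to treat $d$-dimensional polytopes in $K+o(1)B$. Indeed, to a polytope of lower dimension we may add complementary lattice segments of length at most $2\mu\theta$. This replaces it by its product with a cube, and does not decrease its diameter.

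## 4. The affine invariant metric

Let $L$ be regular, with support function $h$. For $u\in S$, let $A(u)$ be the restriction of $D^2h(u)$ to $u^\perp$. The Gauss map carries the Blaschke metric to the metric
$$g=(\det A)^{1/(d+1)}A$$
on $S$. The Blaschke metric is affine invariant [17], in the sense that an invertible affine map $T$ multiplies lengths by $|\det T|^{1/(d+1)}$. Hence
$$\mathcal D(TK)=|\det T|^{1/(d+1)}\mathcal D(K).\tag{4.1}$$
Also, $\mathcal D$ is monotone under inclusion, and $\ell(B)=\pi$.

**Lemma 4.1.** *Let $A$ be positive definite on a Euclidean space of dimension $d-1$, let $g=(\det A)^{1/(d+1)}A$, and let $e\ne0$. There is an ellipsoid of the form*
$$G(A,e)=\{w:Q(w)\le\langle e,w\rangle\},\qquad Q\text{ positive definite},$$
*depending continuously on $A$ and on the direction of $e$, such that*
$$\frac1\zeta\int_{G(A,e)}ww^T\,dw=A,\qquad\frac1\zeta\int_{G(A,e)}w\,dw=c_d\,\frac{ge}{|e|_g}.\tag{4.2}$$

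*Proof.* First let $A=I$ and let $e$ be the first coordinate vector. Take
$$G=\Big\{w_1^2+\frac{w_2^2+\dots+w_{d-1}^2}{d+2}\le2aw_1\Big\},\qquad a^{d+1}=\frac{(d+1)\zeta}{\kappa_{d-1}(d+2)^{d/2}}.$$
This ellipsoid has center $ae$ and volume $V=\kappa_{d-1}(d+2)^{(d-2)/2}a^{d-1}$. Its matrix of second moments is $Va^2\frac{d+2}{d+1}I=\zeta I$. Its first moment is
$$Vae=\zeta\,\frac{d+1}{(d+2)a}\,e=\zeta c_de.$$
Rotating $G$ handles every direction $e$ when $A=I$.

In general, put $T=(\det A)^{-1/(2d+2)}A^{1/2}$ and $G(A,e)=T\,G(I,A^{1/2}e)$. This set has the required form. Since $\det T=(\det A)^{1/(d+1)}$, a change of variables gives (4.2). ∎

For $d\ge3$, the optimal set of edge vectors depends on the direction of travel $e$. A zonotope must use the same set of generators everywhere. This is the reason behind Corollary 1.4.

## 5. An estimate near a vertex

**Proposition 5.1.** *Let $P\subset2dB$ be a $d$-dimensional polytope with vertices in $\Gamma_n$, and let $x_0$ be a vertex. There is $u\in S$ such that $F=\theta\operatorname{dist}(x_0,x(\cdot))$ satisfies*
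$$\operatorname{avg}_{B(u,t)}F\ll t^{1/(d+1)}+\mu^{1/d}\log(1/\theta)\qquad(0<t\le2).\tag{5.1}$$

*Proof.* Choose $d$ facets through $x_0$ with linearly independent normals. For each of them, take $d-1$ independent differences $z_1,\dots,z_{d-1}$ of its vertices. The functional
$$z\mapsto\pm\det(z,z_1,\dots,z_{d-1})/\det\Gamma_n$$
is then an outer normal of the facet. It is integral on $\Gamma_n$ and has norm $\ll\theta^{-(d+1)}$.

Let $b$ be the sum of these $d$ normals, and let $u=b/|b|$. Every other vertex $x$ satisfies $\langle b,x_0-x\rangle\ge1$. Therefore $F=0$ on $B(u,t_0)$ for some $t_0\gg\theta^{d+1}$.

Next we compare two consecutive scales. Put $U=B(u,t)$. The Poincaré inequality for functions of bounded variation and (2.2) give
$$\big|\operatorname{avg}_UF-\operatorname{avg}_{B(u,t/2)}F\big|\ll t^{1-d}\,\theta\sum_E|v_E|\,\sigma_E(U).\tag{5.2}$$
Set $R=\min(t^{-1/(d+1)},\mu^{-1/d})$, and note that $R\ge\mu$.

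Since $h$ is $2d$-Lipschitz, we have $\Delta h(U)\ll t^{d-1}$. By (2.1), the edges with $|v_E|>R$ therefore contribute $\ll1/R$ to the right side of (5.2).

If $|v|\le R$ and $v^\perp$ meets $U$, then $|\langle v,u\rangle|\le tR$. The Voronoi cells of these $v\in\Lambda$ lie in a cylinder of radius $R+\mu$ and height $2(tR+\mu)$. So there are $\ll\theta^{-1}R^{d-1}(tR+\mu)$ such vectors. By (2.3), the edges parallel to any one of them contribute $\ll\theta$.

Altogether, (5.2) is
$$\ll R^{-1}+tR^d+\mu R^{d-1}\ll t^{1/(d+1)}+\mu^{1/d}.$$
Sum this over the $O(\log(1/\theta))$ dyadic scales between $t$ and $t_0$. ∎

**Corollary 5.2.** *We have $\theta\,\delta(K_n,\Gamma_n)\ll1$.*

*Proof.* The ball $B$ lies in $B(u,2)$ for every $u\in S$. Given vertices $x_0,x_1$, average the inequality
$$\operatorname{dist}(x_0,x_1)\le\operatorname{dist}(x_0,x(\nu))+\operatorname{dist}(x_1,x(\nu))$$
over $\nu\in B$, and apply (5.1) twice. ∎

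## 6. Compactness and the upper bound

**Proposition 6.1.** *We have $\limsup\theta\,\delta(K_n,\Gamma_n)\le c_d\mathcal D(K)$.*

*Proof.* Let $P_n\subset K+o(1)B$ be $d$-dimensional polytopes with vertices in $\Gamma_n$. Pass to a subsequence along which $\theta\operatorname{diam}P_n$ converges, say to $M$. We must show that $M\le c_d\mathcal D(K)$.

Choose vertices $x_0,x_1$ of $P_n$ realizing its graph diameter, and define $h_n,F_n$ as in Section 2. By the Blaschke selection theorem, we may assume that $h_n$ converges to the support function $h$ of a compact convex subset of $K$. The functions $F_n$ are homogeneous of degree zero and uniformly bounded by Corollary 5.2. So we may also assume that $F_n\to F$ weak-$*$ in $L^\infty(S)$.

*An inequality for the limit.* Fix $e\in\mathbb R^d$ and a positive definite form $Q$ on $\mathbb R^d$. Use
$$|\langle e,v\rangle|\le Q(v)+(|\langle e,v\rangle|-Q(v))_+$$
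in (2.2). Together with (2.1) and (2.3), this gives
$$\partial_eF_n\le\operatorname{tr}(QD^2h_n)+\frac\theta2\sum_{v\in\Lambda'}(|\langle e,v\rangle|-Q(v))_+\,\sigma_v.$$
Test this against a smooth $\psi\ge0$ with compact support in $\mathbb R^d\setminus\{0\}$. The function
$$v\mapsto(|\langle e,v\rangle|-Q(v))_+\int\psi\,d\sigma_v$$
is bounded, compactly supported and continuous away from $0$, so Lemma 3.2 applies to it.

By the coarea formula, $d\sigma_v(\nu)\,dv=d\sigma_\nu(v)\,d\nu$. In the limit we therefore obtain
$$\partial_eF\le\operatorname{tr}(QD^2h)+\frac1\zeta\int(\langle e,w\rangle-Q(w))_+\,d\sigma_\nu(w)\tag{6.1}$$
as distributions in $\nu\ne0$, for every $e$ and $Q$.

*Smoothing.* Fix a small $\varepsilon>0$. Let $\varphi$ be a smooth probability density on $SO(d)$, supported in $\|R-I\|\le\varepsilon/2$, with $\varphi\ll\varepsilon^{-\dim SO(d)}$. Define
$$f^\varepsilon(\nu)=\int f(R\nu)\varphi(R)\,dR.$$
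On $S$ this operation has a smooth kernel, which is $\ll\varepsilon^{1-d}$ and supported within distance $\varepsilon/2$ of the diagonal. It follows that $F_n^\varepsilon\to F^\varepsilon$ uniformly. It also follows that
$$f^\varepsilon(u)\ll\operatorname{avg}_{B(u,\varepsilon)}f\qquad(u\in S)\tag{6.2}$$
for every $f\ge0$ which is homogeneous of degree zero.

The system (6.1), taken over all $e$ and $Q$, is invariant under rotations. It is also preserved by averaging, and by adding a convex function to $h$. Thus it holds for $F^\varepsilon$ and $h^\varepsilon+\varepsilon|\nu|$. These functions are smooth, so it holds pointwise. The second of them is the support function of a regular body $L\subset(1+O(\varepsilon))K$. Let $A$ and $g$ belong to $L$.

Given $u\in S$ and $0\ne e\in u^\perp$, choose $Q$ on $u^\perp$ as in Lemma 4.1, and extend it to a positive definite form on $\mathbb R^d$. The Hessian of a support function at $u$ annihilates $u$. So, with $G=G(A(u),e)$, (6.1) and (4.2) give
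$$\partial_eF^\varepsilon(u)\le\frac1\zeta\int_GQ(w)\,dw+\frac1\zeta\int_G(\langle e,w\rangle-Q(w))\,dw=c_d|e|_g.$$
Consequently
$$\max F^\varepsilon-\min F^\varepsilon\le c_d\,\ell(L)\le c_d(1+O(\varepsilon))\mathcal D(K).\tag{6.3}$$

*The endpoints.* Let $u_0,u_1$ be the vectors supplied by Proposition 5.1 for $x_0,x_1$. By (5.1), (6.2) and the triangle inequality,
$$F_n^\varepsilon(u_0)\le O(\varepsilon^{1/(d+1)})+o(1),\qquad F_n^\varepsilon(u_1)\ge M-O(\varepsilon^{1/(d+1)})-o(1).$$
Hence the left side of (6.3) is at least $M-O(\varepsilon^{1/(d+1)})$. Let $\varepsilon\to0$. ∎

## 7. A construction

**Proposition 7.1.** *We have $\liminf\theta\,\delta(K_n,\Gamma_n)\ge c_d\mathcal D(K)$.*

Fix a regular body $L\subset\operatorname{int}K$, with support function $h$ and metric $g$. Fix also a smooth function $F$ on $S$ with $|dF|_g<c_d$ everywhere. We will show that
$$\liminf\theta\,\delta(K_n,\Gamma_n)\ge\max F-\min F.\tag{7.1}$$
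This is enough. By smoothing a multiple of a distance function, we can bring the right side arbitrarily close to $c_d\ell(L)$. By (4.1), restricting to $L\subset\operatorname{int}K$ does not change the supremum $\mathcal D(K)$.

In this section, $C$ and $c$ denote positive constants depending only on $d$, $L$ and $F$.

For $u\in S$, let $\nabla F(u)\in u^\perp$ be the Euclidean gradient. Put
$$e=g^{-1}\nabla F(u),\qquad\alpha=(|e|_g/c_d)^{1/d},\qquad G_u=\alpha\,G(A(u),e)\subset u^\perp,$$
with $G_u=\{0\}$ if $e=0$. The sets $G_u$ are uniformly bounded and depend continuously on $u$. Since $\max\alpha<1$, (4.2) gives a constant $q<1$ such that
$$\frac1\zeta\int_{G_u}w\,dw=\nabla F(u),\qquad\frac1\zeta\int_{G_u}ww^T\,dw\le qA(u).\tag{7.2}$$

For $0<\eta\le1$, let $\Omega_u=G_u+[-\eta,\eta]u$. Let $Y_u$ be the convex set with support function
$$y_u(\nu)=\langle\nabla h(u),\nu\rangle+\frac1\zeta\int_{\Omega_u}\Big(\langle v,\nu\rangle_+-\langle v,\nu\rangle\mathbf 1_{\langle v,u\rangle>0}\Big)\,dv.\tag{7.3}$$
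It is a translate of the zonoid $\zeta^{-1}\int_{\Omega_u}[0,v]\,dv$. The function $y_u(\nu)$ is jointly continuous in $u$ and $\nu$.

**Lemma 7.2.** *If $\eta$ is small enough, then $y_u(\nu)\le h(\nu)$ for all $u,\nu\in S$, with equality exactly when $\nu=u$.*

*Proof.* Denote the last term of (7.3) by $b_u(\nu)$. Evaluate it at $\nu=u+z$ with $z\perp u$, writing $v=w+su$ with $w\in G_u$. The integrand equals $|s+\langle w,z\rangle|$ when $s$ lies between $0$ and $-\langle w,z\rangle$, and it vanishes otherwise. Thus (7.2) gives
$$b_u(u+z)\le\frac1{2\zeta}\int_{G_u}\langle w,z\rangle^2\,dw\le\frac q2\langle A(u)z,z\rangle.$$
On the other hand, uniformly in $u$,
$$h(u+z)-\langle\nabla h(u),u+z\rangle=\tfrac12\langle A(u)z,z\rangle+O(|z|^3).$$
By homogeneity, this proves the assertion for $|\nu-u|\le c$, where $c$ does not depend on $\eta$.

For the remaining $\nu\in S$, the difference $h(\nu)-\langle\nabla h(u),\nu\rangle$ has a positive lower bound, while $b_u(\nu)\le C\eta$. ∎

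Fix such an $\eta$. We next choose small parameters $\beta$, $\varepsilon$ and $r$, in that order, with $\varepsilon\le\eta/2$.

By Lemma 7.2 and compactness, there is $\gamma>0$ such that $y_u(\nu)\le h(\nu)-2\gamma$ whenever $|u-\nu|\ge r$. Choose a finite set $\mathcal N\subset S$ so dense that $\max_{u\in\mathcal N}y_u\ge h-\gamma$ on $S$. For $u\in\mathcal N$, let
$$Y_{u,n}=a_{u,n}+\sum_{v\in\Lambda'\cap\Omega_u}[0,\theta v].$$
By Lemma 3.2, we may choose $a_{u,n}\in\Gamma_n$ so that $Y_{u,n}\to Y_u$. Finally, define
$$Z_n=\sum_{v\in\Lambda'\cap\beta B}[0,\theta v],\qquad P_n=Z_n+\operatorname{conv}\bigcup_{u\in\mathcal N}Y_{u,n}.$$
The polytope $P_n$ is $d$-dimensional and has its vertices in $\Gamma_n$. It lies in $L+(C\beta^{d+1}+o(1))B$. So if $\beta$ is small, then $P_n\subset K_n$ for large $n$.

For $u_0\in S$, let $U(u_0)$ be the open cone generated by $\{\nu\in S:|\nu-u_0|<2r\}$. Say that $v\in\Lambda'$ is a *barrier at $u_0$* if $h_{P_n}$ fails to be differentiable at every point of $v^\perp\cap U(u_0)$.

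**Lemma 7.3.** *Suppose that $r$ is small enough and $n$ is large enough. For $u_0,u_1\in S$ with $|u_1-u_0|=r$, let $N$ be the number of barriers $v$ at $u_0$ satisfying $\langle v,u_0\rangle<0<\langle v,u_1\rangle$. Then*
$$F(u_1)-F(u_0)\le(1+C\varepsilon\beta^{-d})\,\theta N.\tag{7.4}$$

*Proof.* By the choice of $\mathcal N$, on $U(u_0)$ we have
$$h_{P_n}=h_{Z_n}+\max\{h_{Y_{u,n}}:u\in\mathcal N,\ |u-u_0|<3r\}.$$
Suppose $v$ is a generator of $Z_n$, or a generator of every $Y_{u,n}$ occurring in this maximum. Then $h_{P_n}-\theta\langle v,\cdot\rangle_+$ agrees on $U(u_0)$ with a convex function. Hence $v$ is a barrier at $u_0$.

Applying Lemma 3.2 to the generators of $Z_n$, we get
$$\theta N\ge c\beta^dr.\tag{7.5}$$

Now let $G'$ be the set of points of $G_{u_0}$ at distance at least $\varepsilon$ from its complement in $u_0^\perp$. Every point of $G'+[-\eta/2,\eta/2]u_0$ is the center of a ball of radius $\varepsilon$ inside $\Omega_{u_0}$. The convex sets $\Omega_u$ are uniformly continuous in $u$. So if $r$ is small, all these points lie in $\Omega_u$ whenever $|u-u_0|<3r$.

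Write $u_1$ as a positive multiple of $u_0+z$, with $z\perp u_0$ and $|z|\le2r$. For small $r$, every primitive vector in the convex set
$$\{w+su_0:w\in G',\ -\langle w,z\rangle<s<0\}$$
is then counted by $N$. By (7.2), the volume of this set is
$$\int_{G'}\langle w,z\rangle_+\,dw\ge\zeta\langle\nabla F(u_0),z\rangle-C\varepsilon r.$$
Also $F(u_1)-F(u_0)\le\langle\nabla F(u_0),z\rangle+Cr^2$. Taking $r\le\varepsilon$ and using the uniformity in Lemma 3.2, we obtain
$$\theta N\ge F(u_1)-F(u_0)-C\varepsilon r.$$
Combining this with (7.5) proves (7.4). ∎

*Proof of Proposition 7.1.* Choose $u^-,u^+\in S$ within distance $r$ of a minimum point and a maximum point of $F$, respectively. We may take them in the interiors of the normal cones of vertices $x^-,x^+$ of $P_n$.

Consider any path of $m$ edges from $x^-$ to $x^+$. It determines a continuous curve on $S$ from $u^-$ to $u^+$. We choose the curve to stay in the interiors of the normal cones of the successive vertices, except at $m$ *crossing times*. At those times it passes through the relative interiors of the successive walls.

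Starting at $u^-$, cut the curve each time it first reaches distance $r$ from the previous cut. This gives finitely many complete pieces, followed by a final piece along which $F$ changes by at most $Cr$.

Take a complete piece, from $u_0$ to $u_1$, and a barrier $v$ counted in Lemma 7.3. The piece meets $v^\perp\cap U(u_0)$ at an interior time. Since $h_{P_n}$ is not differentiable there, this is a crossing time, belonging to some edge $E$. Near that point, $h_{P_n}$ is nondifferentiable only on $v_E^\perp$. Therefore $v\parallel E$.

The barriers counted by $N$ are pairwise nonparallel, because they are primitive and satisfy $\langle v,u_0\rangle<0$. So the piece contains at least $N$ crossing times in its interior. Summing (7.4) over the complete pieces gives
$$\max F-\min F-Cr\le(1+C\varepsilon\beta^{-d})\,\theta m.$$
This holds for every path from $x^-$ to $x^+$, so it holds with $m$ replaced by $\delta(K_n,\Gamma_n)$. Let $n\to\infty$, then $r\to0$, and then $\varepsilon\to0$. We obtain (7.1). ∎

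## 8. Proof of Theorem 1.2

By (4.1) and John's theorem, we may assume that $B\subset K\subset dB$. Then $\mathcal D(K)\ge\ell(B)=\pi$. Proposition 7.1 and Corollary 5.2, applied with $K_n=K$ and $\Gamma_n=n^{-1}\mathbb Z^d$, give $\mathcal D(K)\ll1$. ∎

## 9. Proof of Theorem 1.1

Let $H_n$ be convex bodies satisfying (1.1), with volumes $V_n\to\infty$. It suffices to prove (1.2) along some subsequence.

Choose linear maps $T_n$ such that a translate of $T_nH_n$ lies between $B$ and $dB$. Put $\Gamma_n=T_n\mathbb Z^d$. Then $\theta\asymp V_n^{-1/(d+1)}$.

Every nonzero vector of the dual of $\Gamma_n$ has length at least $\operatorname{lw}(H_n)/(2d)$. By transference, the covering radius of $\Gamma_n$ is $\ll1/\operatorname{lw}(H_n)$. Hence (1.1) gives
$$\mu\ll\log^{-(d+1)}V_n,$$
so the sequence $\Gamma_n$ is fine.

Translate $T_nH_n$ by a vector of $\Gamma_n$ to bring the center of the above balls within $o(1)$ of the origin, and call the result $K_n$. By Blaschke selection, a subsequence converges to a body $K$ with $B\subset K\subset dB$. Propositions 6.1 and 7.1 yield
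$$\theta\,\delta(H_n)=\theta\,\delta(K_n,\Gamma_n)\to c_d\mathcal D(K).$$
For every $\varepsilon>0$ we eventually have $(1-\varepsilon)K\subset K_n\subset(1+\varepsilon)K$. So (4.1) and monotonicity give
$$\theta\,\mathcal D(H_n)=\mathcal D(K_n)\to\mathcal D(K).$$
The last limit is positive and finite by Theorem 1.2. Dividing the two limits gives (1.2). ∎

## 10. Proofs of Corollaries 1.3 and 1.4

Corollary 1.3 follows from Theorems 1.1 and 1.2 and (4.1).

For Corollary 1.4, we first recall the upper bound for zonotopes from [12], with its short proof. A zonotope with $m$ pairwise nonparallel generators $v_i$ has diameter $m$. If it is a lattice polytope in $[0,k]^d$, then the $v_i$ are integral and $\sum\|v_i\|_1\le dk$. Thus, as $p\to\infty$,
$$m\le\frac{dk}p+\frac12\sum_{v\text{ primitive}}\Big(1-\frac{\|v\|_1}p\Big)_+=\frac{dk}p+(1+o(1))\frac{2^{d-1}p^d}{(d+1)!\,\zeta}.$$
Optimizing in $p$, we find
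$$\limsup_{k\to\infty}\frac{\delta_z(d,k)^{d+1}}{k^d}\le\frac{2^{d-1}(d+1)^d}{d!\,\zeta}.$$

The ball inscribed in the unit cube shows that $\mathcal D([0,1]^d)\ge\pi2^{-d/(d+1)}$. By Corollary 1.3,
$$\liminf_{k\to\infty}\left(\frac{\delta(d,k)}{\delta_z(d,k)}\right)^{d+1}\ge r_d:=\frac{\pi^{d+1}\kappa_{d-1}\,d!}{2^{2d-1}(d+2)^{(d+2)/2}}.$$
We have
$$r_3=\frac{3\pi^5}{16\cdot5^{5/2}}>1.02,\qquad r_4=\frac{\pi^6}{864}>1.11.$$
Using $\kappa_{d+1}=2\pi\kappa_{d-1}/(d+1)$, we also get
$$\frac{r_{d+2}}{r_d}=\frac{\pi^3}8\Big(1-\frac2{d+4}\Big)^{(d+4)/2}\ge\frac{\pi^3}8\cdot\frac8{27}>1.$$
Hence $r_d>1$ for all $d\ge3$. ∎

## Appendix: Proof of Lemma 3.2

Let $C\subset\rho B$ be convex. Constants here may depend on $\rho$. The Voronoi cells of $\Lambda$ have volume $\theta$ and radius at most $\mu$, so
$$|\theta\,\#(\Lambda\cap C)-\operatorname{Vol}(C)|\le\operatorname{Vol}(\partial C+\mu B)\ll\mu.\tag{A.1}$$
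Writing $\operatorname{M\ddot ob}$ for the Möbius function, we have
$$\#(\Lambda'\cap C)=\sum_{m\ge1}\operatorname{M\ddot ob}(m)\,\#\big((\Lambda\setminus\{0\})\cap m^{-1}C\big).$$
Fix $M$. By (A.1), the terms with $m\le M$, multiplied by $\theta$, sum to $\zeta^{-1}\operatorname{Vol}(C)+O(1/M)+o(1)$.

The terms with $m>\rho/\lambda_1$ vanish. For $r\ge\lambda_1$, (3.1) gives
$$\theta\,\#(\Lambda\cap rB)\ll r(r+\mu)^{d-1}.$$
It also gives $\lambda_1\gg\theta$. Hence the remaining terms, multiplied by $\theta$, contribute
$$\ll\sum_{M<m\le\rho/\lambda_1}\Big(\frac1{m^d}+\frac{\mu^{d-1}}m\Big)\ll\frac1M+\mu\log\frac1\theta.$$
Letting $n\to\infty$ and then $M\to\infty$ proves the first assertion. The second follows by approximating $\phi$ from above and below by step functions. ∎
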